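\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qur}{\QQ_2^{\mathrm{ur}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Differences of Misiurewicz parameters and algebraic units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_0$ and $c_1$ be Misiurewicz parameters for $z^2+c$, of types $(m,n)$ and $(m,\ell)$, where $\ell$ is a proper divisor of $n$. Benedetto and Goksel proved, for primes $\ell\leq 1024$ and under an irreducibility assumption, that the product of the differences $c_0-c_1$ over all $c_1$ is not an algebraic unit. We prove unconditionally that no individual difference is a unit, for a range of types that includes every period $\ell$. In particular, this holds for all but finitely many triples with $m\geq 3$, $n\geq 5\ell$ and $n\nmid 2(m-1)$. We also exhibit a unit difference, so the exact dynamical analogue of Li's theorem on singular moduli is false.
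\end{abstract}

\maketitle

\section{Introduction}
Let $f_c(z):=z^2+c$, write $f_c^i$ for its $i$-th iterate, and set $a_i:=f_c^i(0)\in\ZZ[c]$. A complex number $c$ is a \emph{Misiurewicz parameter of type $(m,n)$} if the orbit of $0$ under $f_c$ enters a cycle of exact period $n$ after exactly $m\geq 2$ steps. With
\[ H_n:=\prod_{k|n}a_k^{\mu(n/k)}\in\ZZ[c] \]
denoting the Gleason polynomial, these parameters are the roots of the monic integer polynomial
\[ G_{m,n}:=\prod_{k|n}(a_{m+k-1}+a_{m-1})^{\mu(n/k)}\cdot
\begin{cases} H_n^{-1} & \text{if } n\mid m-1,\\ 1 & \text{if } n\nmid m-1.\end{cases} \]
It is conjectured that $G_{m,n}$ is irreducible over $\QQ$. Goksel \cite{Gok19,Gok20} and Buff, Epstein, and Koch \cite{BEK} proved this for $n\leq 3$.

In the dictionary of Baker and DeMarco \cite{BD}, Misiurewicz parameters correspond to singular moduli, and Li \cite{Li} showed that a difference of two singular moduli is never a unit. Benedetto and Goksel \cite[Question 1.1]{BG3} asked when a difference of two Misiurewicz parameters is a unit. For many pairs of types it always is \cite{BG1,BG2}. The case studied in \cite{BG3} is the following.

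\begin{question}\label{ques}
Let $\ell$ be a proper divisor of $n$, and let $c_0$ and $c_1$ have types $(m,n)$ and $(m,\ell)$. Can $c_0-c_1$ be an algebraic unit?
\end{question}

The non-unit conjecture \cite[Conjecture 1.3]{BG2} predicts that $G_{m,\ell}(c_0)$ is not a unit, that is, that $c_0-c_1$ is a non-unit for \emph{at least one} $c_1$. Assuming that $G_{m,n}$ and $G_{m,\ell}$ are irreducible, Benedetto and Goksel proved this for $\ell\leq 2$ in \cite{BG2}, and for primes $\ell\leq 1024$ in \cite[Theorem 1.3]{BG3}. They observed that the conclusion would extend to \emph{every} $c_1$ if $\QQ(c_0)$ and $\QQ(c_1)$ were also linearly disjoint. Our main result reaches this stronger conclusion with no irreducibility or disjointness assumption.

\begin{thm}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $m\geq 3$, and let $\ell$ be a proper divisor of $n$ such that
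\begin{equation}\label{eq:gcd}
2\gcd(n,m-1)\leq n-\ell .
\end{equation}
Suppose that either
\begin{enumerate}
\item[(a)] $\ell\leq 2^{m-5}$, or
\item[(b)] $n\geq 5\ell$ and $n\geq n_0$.
\end{enumerate}
Let $c_0$ be any root of $G_{m,n}$ and $c_1$ any root of $G_{m,\ell}$. Then $G_{m,n}$ is irreducible over $\QQ(c_1)$, and $c_0-c_1$ is not an algebraic unit.
\end{thm}

If $n\geq 3\ell$ and $n\nmid 2(m-1)$, then \eqref{eq:gcd} holds. Moreover, (a) fails for only finitely many triples with $n<n_0$. This gives the following statement.

\begin{cor}
For all but finitely many triples $(m,n,\ell)$ with $m\geq 3$, $\ell\mid n$, $n\geq 5\ell$ and $n\nmid 2(m-1)$, the answer to Question~\ref{ques} is no.
\end{cor}

Some restriction on the types is necessary.

\begin{prop}\label{prop:example}
There are Misiurewicz parameters $c_0$ of type $(3,2)$ and $c_1$ of type $(3,1)$ such that $\QQ(c_0)=\QQ(c_1)$ and $c_0-c_1$ is a unit.
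\end{prop}

We do not determine all unit differences. Our method does not treat $m=2$, the triples violating \eqref{eq:gcd}, or the ratios $n/\ell\leq 4$ when $\ell>2^{m-5}$, and we do not compute $n_0$. For the weaker, conditional statement of \cite{BG3}, Theorem~\ref{thm:value} below gives more: if $m\geq 2$, $\ell\mid n$, $n\geq 3\ell$, and $G_{m,n}$ is irreducible over $\QQ$, then $G_{m,\ell}(c_0)$ is not a unit.

The paper is organized as follows. If $\QQ(c_0)$ and $\QQ(c_1)$ are not linearly disjoint, then the Galois actions on the two sets of roots share a nontrivial irreducible representation $V$. The $2$-adic results of Section~\ref{sec:prelim} force $V$ to be unramified at $2$. Section~\ref{sec:hodge} uses the Hodge index theorem on a dynatomic curve to prove an irreducibility criterion that excludes such a $V$ in case~(a). Section~\ref{sec:modp} shows that $G_{m,n}$ has few multiple roots modulo every odd prime, so that in case~(b), $V$ cannot ramify anywhere. In Section~\ref{sec:value} we show that $G_{m,n}(c_1)$ is not a unit, and in Section~\ref{sec:main} we prove Theorem~\ref{thm:main}. Section~\ref{sec:example} is an appendix containing the proof of Proposition~\ref{prop:example}.

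\section{Preliminaries}\label{sec:prelim}
Throughout the paper, we write
\[ e:=2^{m-1},\qquad M:=m+n-1,\qquad B_s:=a_s+a_{m-1}, \]
and we let $T_n$ be the set of roots of $G_{m,n}$. The polynomial $G_{m,n}$ divides $B_M$, which has simple roots; see \cite[Section 2]{BG1}. The degree $h_n$ of $H_n$ satisfies
\[ 2^{n-2}\leq 2^{n-1}-2^{\lfloor n/2\rfloor}+1\leq h_n\leq 2^{n-1}. \]

Fix an embedding $\overline{\QQ}\subseteq\overline{\QQ}_2$, with valuation $v_2$ and inertia group $I$. Modulo $2$, the polynomial $a_k\equiv c+c^2+\dots+c^{2^{k-1}}$ is additive, with derivative $1$. Its roots lie in $\FF_{2^k}$, because $a_k^2+a_k\equiv c^{2^k}+c$. Thus $H_n$ has $h_n$ distinct roots modulo $2$, all in $\FF_{2^n}$, and $a_k$ vanishes at such a root if and only if $n\mid k$. Since $a_{m+k-1}+a_{m-1}\equiv a_k^e$, we have
\[ G_{m,n}\equiv H_n^{e_n}\pmod 2,\quad\text{where}\quad
e_n:=\begin{cases} e-1&\text{if } n\mid m-1,\\ e&\text{if } n\nmid m-1.\end{cases} \]
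Hence $T_n$ meets $h_n$ residue classes, each in $e_n$ points. We call these sets of $e_n$ points \emph{clusters}. By \cite[Theorem 1.3]{Gok19} or \cite[Theorem 3.3]{BG1},
\begin{equation}\label{eq:val}
v_2(a_n(\gamma))=1/e_n\quad\text{for all }\gamma\in T_n .
\end{equation}
It follows that the clusters are exactly the orbits of $I$. For a cluster $C$, let $W_C$ be the space of complex functions on $C$ with sum zero.

\begin{lemma}\label{lem:wild}
Suppose that $m\geq 3$ and $n\nmid m-1$, and let $\delta=\gcd(n,m-1)$. For each cluster $C\subseteq T_n$, the representation $W_C$ of $I$ is irreducible. It is isomorphic to $W_{C'}$ for at most $2^{\delta-1}(2^\delta-1)$ clusters $C'\subseteq T_n$.
\end{lemma}

\begin{proof}
The polynomial $f_c^{m-1}(z)$ is even in $z$ and congruent to $z^e+a_{m-1}$ modulo $2$. Therefore
\begin{equation}\label{eq:BM}
B_M=a_n^e+2a_{m-1}+2a_n^2R\quad\text{for some } R\in\ZZ[c].
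\end{equation}
Let $\gamma\in C$, let $\alpha\in\Qur$ be the root of $a_n$ in the same residue class, and set $\pi=a_n(\gamma)$ and $b=a_{m-1}(\alpha)$. Then $b$ is a unit. Since $a_n'\equiv a_{m-1}'\equiv 1\pmod 2$, we have $a_{m-1}(\gamma)\equiv b+\pi\pmod{\pi^2}$.

Fix $\varpi$ with $\varpi^{e-1}=2$, and put $Y=\pi/\varpi$, so that $v_2(Y)=-1/(e(e-1))$ by \eqref{eq:val}. Write $x\sim y$ if $v_2(x-y)>0$. As $e\geq 4$, we have $\pi^2/\varpi\sim 0$, and \eqref{eq:BM} gives
\[ Y^e+Y+b/\varpi\sim 0 . \]
Define $\alpha',b',Y'$ in the same way from a root $\gamma'$ in a cluster $C'$. Choose a unit $s\in\Qur$ with $s^eb\equiv b'\pmod 2$, and let $Z=Y'-sY$. Since $2Y^e\sim 0$, the binomial theorem gives $Z^e\sim (Y')^e-s^eY^e$, and so
\begin{equation}\label{eq:AS}
Z^e+Z\sim (s^e-s)Y .
\end{equation}

First take $C'=C$ and $s=1$. Then $v_2(Z)\geq 0$, and hence $v_2(\gamma-\gamma')\geq 1/(e-1)$. The sum of these valuations over the $e-1$ roots $\gamma'\neq\gamma$ in $C$ is $v_2(B_M'(\gamma))$, which equals $1$ by \eqref{eq:BM}. Thus each of them is $1/(e-1)$, and $e(e-1)$ divides $[\Qur(\gamma,\gamma'):\Qur]$. So $I$ is doubly transitive on $C$, and $W_C$ is irreducible.

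Next suppose that the residue of $b'/b$ is not in $\FF_e$. Then $s^e-s$ is a unit, and \eqref{eq:AS} gives $v_2(Z)=v_2(Y)/e$. Hence $e^2$ divides the degree of $\Qur(\gamma,\gamma',\varpi)$ over $\Qur$. As $\Qur(\varpi)/\Qur$ is Galois of odd degree, $e^2$ also divides the degree of $\Qur(\gamma,\gamma')$. So $I$ is transitive on $C\times C'$, and $W_C\not\cong W_{C'}$.

Thus, if $W_C\cong W_{C'}$, the residue of $b'/b$ lies in $\FF_e^\times\cap\FF_{2^n}^\times=\FF_{2^\delta}^\times$. The residue of $b'$ determines that of $\alpha'$ up to adding a common root of $a_n$ and $a_{m-1}$ modulo $2$. These common roots are the $2^{\delta-1}$ roots of $a_\delta$, and the bound follows.
\end{proof}

We also need a standard form of the uncertainty principle for permutation representations.

\begin{lemma}\label{lem:uncertainty}
Let a group act transitively on a finite set $T$, and let $V\subseteq\CC^T$ be a subrepresentation. If all functions in a subspace $V_0\subseteq V$ are supported on $T_0\subseteq T$, then $|T|\dim V_0\leq |T_0|\dim V$.
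\end{lemma}

\begin{proof}
By transitivity, every diagonal entry of the orthogonal projection onto $V$ is $\dim V/|T|$. The diagonal entries of the projection onto $V_0$ are no larger, vanish outside $T_0$, and have sum $\dim V_0$.
\end{proof}

\section{Irreducibility over fields unramified at $2$}\label{sec:hodge}

\begin{thm}\label{thm:irred}
\textup{(a)} Let $\ell\mid n$, and let $L$ be a number field in which $2$ is unramified, with all residue degrees dividing $\ell$. If $e_nn/\ell>6n+4m$, then $G_{m,n}$ is irreducible over $L$.

\textup{(b)} There is an absolute constant $n_1$ such that $G_{m,n}$ is irreducible over $\QQ$ whenever $m\geq 3$ and $n\geq n_1$.
\end{thm}

We need two lemmas. The first is a connectedness statement of the kind that Bost \cite{Bost} derived from the arithmetic Hodge index theorem.

Let $X$ be a smooth, geometrically irreducible projective curve over a number field $E$. For each place $v$ of $E$, let $|\cdot|_v$ extend a standard absolute value on $\QQ$, and let $N_v=[E_v:\QQ_v]/[E:\QQ]$. Let $P\in X(E)$, with a local parameter $t_P\in E(X)$. A \emph{disk at $P$} is the image $\Delta_{P,v}$ of an analytic open embedding $\phi$ of the open unit disk over $\CC_v$ into $X$, with $\phi(0)=P$. Its \emph{radius} is $r_{P,v}=|(t_P\circ\phi)'(0)|_v$. Its \emph{Green function} $g_{P,v}$ is $-\log|\phi^{-1}|_v$ on the disk and $0$ elsewhere.

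\begin{lemma}\label{lem:hodge}
Let $S=S_1\sqcup S_2\subseteq X(E)$ be finite, with $S_1,S_2$ nonempty. For each $P\in S$ and each $v$, choose a disk at $P$, in such a way that $\Delta_{P,v}\cap\Delta_{Q,v}=\emptyset$ for $P\in S_1$ and $Q\in S_2$. Assume that the sums below have finitely many nonzero terms. Then for some $P\in S$,
\[ \sum_v N_v\bigg(\log r_{P,v}+\sum_{Q\in S\smallsetminus\{P\}}g_{P,v}(Q)\bigg)\leq 0 . \]
\end{lemma}

\begin{proof}
Let $u_P=|S_2|$ on $S_1$ and $u_P=-|S_1|$ on $S_2$, so that $D=\sum u_PP$ has degree zero. Let $\langle\cdot,\cdot\rangle_v$ be N\'eron's local pairing, with the sign for which its kernel has singularity $-\log|x-y|_v$. Extend it to divisors with common support by taking finite parts with respect to the $t_P$, as in \cite[Section 5]{Gross}. The sum $\sum_vN_v\langle D,D\rangle_v$ is a negative multiple of the N\'eron--Tate height of $D$, so it is at most $0$.

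The pairing $\langle\cdot,\cdot\rangle_v$ is the energy pairing on the complex or Berkovich analytification of $X$; see \cite{Thu} for the latter. On measures of total mass zero with continuous potentials, it is positive semidefinite. Fix $v$ and drop it from the notation. By shrinking the disks and passing to the limit afterwards, we may assume that each $\phi$ extends to an embedding of a larger disk. Then $g_P$ is a potential of $\delta_P-\nu_P$, where $\nu_P$ is harmonic measure on the boundary of $\Delta_P$. (For finite $v$, it is the unit mass at the boundary point.) With $\nu=\sum u_P\nu_P$, we obtain
\begin{align*}
\langle D,D\rangle &\geq \langle D,D\rangle-\langle\nu,\nu\rangle=\langle D-\nu,D+\nu\rangle\\
&=\sum_Pu_P^2\log r_P+\sum_{P\neq Q}u_Pu_Q\Big(g_P(Q)+\int g_P\,d\nu_Q\Big).
\end{align*}
Terms with $P$ and $Q$ in different sets $S_i$ vanish, and in the others $u_P=u_Q$. Since $g_P\geq 0$, it follows that
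\[ \langle D,D\rangle\geq\sum_Pu_P^2\Big(\log r_P+\sum_{Q\neq P}g_P(Q)\Big). \]
Summing over $v$ proves the lemma.
\end{proof}

The second lemma is needed only for $m=3$.

\begin{lemma}\label{lem:lyap}
For $\gamma\in T_n$, let $\nu_\gamma$ be the uniform probability measure on the postcritical cycle of $f_\gamma$. If $n$ is large enough, then the average of $\int\log^+|2z|\,d\nu_\gamma$ over any Galois orbit in $T_n$ is at most $0.9$.
\end{lemma}

\begin{proof}
For $c$ in the Mandelbrot set, the filled Julia set $K_c$ is connected and has capacity $1$, and its equilibrium measure $\mu_c$ is invariant. We first claim that
\begin{equation}\label{eq:086}
\int\log^+|2z|\,d\mu_c<0.86 .
\end{equation}
Let $\psi(w)=w+\cdots$ be the conformal map from $|w|>1$ onto $\CC\smallsetminus K_c$. Then $h(w)=1/(\psi(1/w)-c)$ is a normalized univalent function on the unit disk. Baernstein's theorem \cite[Theorem 1]{Bae} says that the circular means of any convex nondecreasing function of $\log|h|$ are largest for the Koebe function. Using $z^2=f_c(z)-c$, invariance, and Fatou's lemma, we get
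\[ \int\log^+\frac1{|2z|}\,d\mu_c=\frac12\int\log^+\frac{1}{4|z-c|}\,d\mu_c
\leq\frac2\pi\int_0^{1/4}\frac{\log(1/4x)}{\sqrt{1-x^2}}\,dx\leq\frac{2}{\pi\sqrt{15}} . \]
Since $0\in K_c$, we also have $\int\log|2z|\,d\mu_c=\log 2$, and \eqref{eq:086} follows.

Suppose the lemma fails for a sequence of Galois orbits with $n\to\infty$. The pairs $(c,\nu)$, with $c$ in the Mandelbrot set and $\nu$ a probability measure on $K_c$, form a compact space. Let $\Pi$ be a weak limit of the uniform measures on the pairs $(\gamma,\nu_\gamma)$ coming from these orbits. The discriminant of a cycle is a nonzero algebraic integer. So for $R>0$, the average of
\[ \iint\max\{\log|z-w|,-R\}\,d\nu_\gamma\,d\nu_\gamma \]
over an orbit is at least $-R/n$. Letting $n\to\infty$ and then $R\to\infty$, the $\Pi$-average of $\iint\log|z-w|\,d\nu\,d\nu$ is nonnegative. But this double integral is at most $0$, with equality only for $\nu=\mu_c$. Hence $\nu=\mu_c$ for $\Pi$-almost every pair, contradicting \eqref{eq:086}.
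\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irred}]
Let $L$ and $\ell$ be as in the first sentence of (a), let $q=n/\ell$, and suppose that $G_{m,n}$ has a nontrivial factorization over $L$. Use coordinates $c$ and $t=z+a_{m-1}(c)$ on the $(c,z)$-plane, and write
\[ F(c,t)=f_c^n(z)-z,\quad\text{so that}\quad F(c,0)=B_M(c). \]
The points of exact period $n$ lie on a single geometrically irreducible component of $F=0$, by a theorem of Bousch; see \cite{BT}. Let $X$ be its smooth projective model, with the automorphism $\tau(c,z)=(c,f_c(z))$.

For $\gamma\in T_n$, let $P_\gamma$ be the point $(c,t)=(\gamma,0)$, and let $J=J_\gamma=B_M'(\gamma)\neq0$. Then $F=0$ is smooth at $P_\gamma$, and $t$ is a local parameter on $X$ there. Let
\[ S=\{\tau^{\ell j}P_\gamma:\gamma\in T_n,\ 0\leq j<q\}, \]
divided into $S_1$ and $S_2$ according to the factor of which $\gamma$ is a root. Take $E=L(T_n)$. We construct disks at the points $P_\gamma$, and transport them and the local parameters by $\tau^{\ell j}$. Since $\tau$ preserves $c$, the disjointness hypothesis of Lemma~\ref{lem:hodge} holds at any place where the disks at distinct points $P_\gamma$ have disjoint projections to the $c$-line.

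\smallskip
\textbf{Odd places.}
We have $F(\gamma+Jx,J^2y)/J^2=x+\cdots$, where the remaining terms have integral coefficients and are divisible by $y$ or $x^2$. Solving for $x$ as an integral power series in $y$ gives a disk of radius $|J|_v^2$. It lies over $|c-\gamma|_v<|J|_v$, where $B_M$ has no root other than $\gamma$. By the ultrametric inequality, these regions are disjoint. At almost all places the radii are $1$ and no disk contains two points of $S$.

\smallskip
\textbf{Places above $2$.}
Put $b=2z$, $y=f_c(z)-z$, and $y_k=f_c^k(z)-z$. Then $y_{k+1}=y_k^2+by_k+y$. So $F=y_n$ is a polynomial in $\ZZ[b,y]$ that is monic in $y$ and equals $a_n(y)$ at $b=0$. By Hensel's lemma, its roots $y$ are integral power series in $b$ whose constant terms have distinct residues. Hence the part of $F=0$ where $|2z|_v<1$ is a disjoint union of disks with coordinate $2z$, distinguished by the residue of $y$. The map $\tau$ permutes these disks, squaring that residue. We take the one containing $P_\gamma$.

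At $P_\gamma$, the value $y=B_m(\gamma)$ has the same residue as $\gamma^e$. So $\tau^{\ell j}P_{\gamma'}$ lies in this disk exactly when $(\gamma')^{2^{\ell j}}$ and $\gamma$ have the same residue. For each $j$ there are $e_n$ such roots $\gamma'$. They are all conjugate to $\gamma$ over $L$, because the decomposition group over $L$ contains the inertia group and a lift of the $\ell$-th power of Frobenius. Thus the disjointness hypothesis holds.

The disk contains $qe_n-1$ other points of $S$. All have integral $z$-coordinate, so the Green function is at least $\log2$ at each of them. At $P_\gamma$ we have $J\,dc=(1-\lambda)\,dt$, where $\lambda$ is the multiplier of the cycle and $|\lambda|_v<1$. Also $|dc/dz|_v=1$, since $c=y+z-z^2$ and $y$ is an integral power series in $2z$. The radius is therefore $2|J|_v$, which is at least $4|J|_v^2$ because $B_M'\equiv0\pmod2$. Altogether,
\[ \log r_{P,v}+\sum_{Q\neq P}g_{P,v}(Q)\geq 2\log|J|_v+(qe_n+1)\log2 . \]

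\smallskip
\textbf{Archimedean places.}
Choose $\rho_1,\rho_2>0$, depending on $\gamma$ and $v$, so that $|F|\leq1$ for $|c-\gamma|\leq\rho_1$ and $|t|\leq\rho_2$. Put $x=(c-\gamma)/\rho_1$ and $\beta=\rho_1|J|\leq1$. The Schwarz--Pick lemma gives
\[ |B_M(c)|\geq|x|(\beta-|x|)\quad\text{and}\quad |F(c,t)-B_M(c)|\leq2|t|/\rho_2 . \]
By Rouch\'e's theorem, for $|t|<\rho_2\beta^2/8$ the equation $F=0$ has exactly one solution with $|x|<\beta/2$. This gives a disk of radius $|J|^2\rho_1^2\rho_2/8$. Since $B_M$ has no other root with $|x|<\beta$, the regions $|x|<\beta/2$ for distinct $\gamma$ are disjoint.

\smallskip
\textbf{Conclusion.}
We apply Lemma~\ref{lem:hodge}. The terms $2\log|J|_v$ cancel by the product formula, so for some $\gamma\in T_n$,
\begin{equation}\label{eq:key}
(qe_n-2)\log2\leq\sum_{v|\infty}N_v\log\frac1{\rho_1^2\rho_2}.
\end{equation}
It remains to choose $\rho_1$ and $\rho_2$. Define $w_0=0$ and $w_k=w_{k-1}^2+c$, except that $w_{m-1}=w_{m-2}^2+c-t$. Then $F=w_M+w_{m-1}$. The errors $d_k=|w_k-a_k(\gamma)|$ satisfy $|F|\leq d_M+d_{m-1}$ and
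\begin{equation}\label{eq:rec}
d_{k+1}\leq\big(2|a_k(\gamma)|+d_k\big)d_k+\rho_1,
\end{equation}
with an extra term $\rho_2$ when $k+1=m-1$.

Take $\rho_1=4^{-M}$ and $\rho_2=4^{-n-1}$. As $|a_k(\gamma)|\leq2$, induction on $k\leq M$ gives
\[ 4^{M-k}d_k\leq\Big(\frac13+\frac14\Big)\exp\Big(\sum_{i<k}\frac{d_i}4\Big)\leq\frac7{12}\exp\Big(\frac1{16}\Big)<\frac34 . \]
So $|F|<1$, and \eqref{eq:key} reads $qe_n\leq6n+4m$. This proves (a).

With $L=\QQ$ and $\ell=1$, part (a) gives (b) for $m\geq4$ and $n\geq17$. For $m=3$, let $\eta=0.01$ and take instead
\[ \rho_1=\rho_2=\frac{\eta}{M+1}\prod_{k<M}\max\{1,2|a_k(\gamma)|+\eta\}^{-1}. \]
Then \eqref{eq:rec} gives $d_k\leq\eta$ for $k\leq M$, so $|F|<1$. The numbers $|a_k(\gamma)|$ with $2\leq k<M$ are the absolute values of the points of the cycle. By Lemma~\ref{lem:lyap}, the right side of \eqref{eq:key} is at most $2.73n+O(\log n)$. For $n\geq3$ the left side is $(4n-2)\log2$, and $4\log2>2.77$. Hence $n$ is bounded.
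\end{proof}

\section{A bound for multiple roots modulo odd primes}\label{sec:modp}
In this section, $p$ is an odd prime, and all polynomials have coefficients in $\overline{\FF}_p$. We write $a=a_{m-1}$. All implied constants are absolute; in particular, they do not depend on $p$.

\begin{thm}\label{thm:gcd}
In $\overline{\FF}_p[c]$, we have $\deg\gcd(B_M,B_M')=O\big(M\,2^{m+3M/4}\big)$.
\end{thm}

We first prove a weaker bound, by a variant of the classical treatment of hyperelliptic equations over function fields \cite{Mason}.

\begin{lemma}\label{lem:simple}
There is an absolute constant $0<\epsilon\leq1$ such that for $s\geq m+3$, the polynomial $B_s$ has at least $\epsilon2^s-O(2^m)$ simple roots.
\end{lemma}

\begin{proof}
Let $N$ be the number of simple roots. Choose $w$ and $\theta_1,\dots,\theta_4$ with
\[ w^2=-c-a,\quad \theta_1^2=w-c,\quad\theta_3^2=-w-c,\quad\theta_2=-\theta_1,\quad\theta_4=-\theta_3 . \]
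They generate a Galois extension of $\overline{\FF}_p(c)$ of degree dividing $8$, which is therefore tame. Let $h$ be the height on this field that extends the degree on $\overline{\FF}_p[c]$. The $\theta_i$ are distinct, integral over $\overline{\FF}_p[c]$, and of height $O(2^m)$.

Put $x=a_{s-2}$ and $u_i=x-\theta_i$, so that $B_s=u_1u_2u_3u_4$. Let $\omega_i=u_i'/u_i$, where the derivative is taken with respect to $c$, and define
\[ \eta_i=u_ju_k(\omega_j-\omega_k)^2\quad\text{for }\{i,j,k\}=\{1,2,3\}. \]

We count the poles of $\eta_i$. By tameness, $(c-c_*)\omega_j$ is regular above each finite point $c_*$. So the $O(2^m)$ points $c_*$ above which two of the $\theta_j$ agree contribute $O(2^m)$ to $h(\eta_i)$. A place above any other finite $c_*$ is unramified, and at most one $u_j$ vanishes there, to the same order as $B_s$. So $\eta_i$ has at most a simple pole there, and has no pole unless $c_*$ is a simple root of $B_s$. At a place above $\infty$ we have $|u_j|=|x|>|\theta_j|$. Differentiating $u_j/u_k=1+(\theta_k-\theta_j)/u_k$ then gives $|\eta_i|\leq|\theta_k-\theta_j|^2$. Hence
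\[ h(\eta_i)\leq N+O(2^m). \]

The $\eta_i$ are not all zero. Otherwise $\omega_1=\omega_2=\omega_3$, so that $u_2-u_1=2\theta_1$ and $u_1+u_2-2u_3=2\theta_3$ have the same logarithmic derivative. Then $(\theta_3/\theta_1)^2=(c+w)/(c-w)$ has derivative zero, and so does $w/c$. This is impossible, because $(w/c)^2=-2/c+\cdots$ has a simple pole at $c=0$.

Since $\eta_iu_i=u_1u_2u_3(\omega_j-\omega_k)^2$, suitable square roots of the three elements $\eta_iu_i$ have sum zero. Thus $x$ is a root of
\[ \prod_{\pm,\pm}\Big(\sqrt{\eta_1(X-\theta_1)}\pm\sqrt{\eta_2(X-\theta_2)}\pm\sqrt{\eta_3(X-\theta_3)}\Big). \]
This is a polynomial in $X$ of degree at most $2$, with coefficients of height $O(N+2^m)$. It is nonzero, because the functions $\sqrt{X-\theta_i}$ are linearly independent. Therefore $2^{s-3}=h(x)=O(N+2^m)$.
\end{proof}

A multiple root of $B_M$ is a tangency between the plane curves $x=a_j(c)$ and $f_c^{M-j}(x)=-a$. We count such tangencies with an auxiliary polynomial in a point and a slope, an idea used in incidence geometry by Ellenberg, Solymosi, and Zahl \cite{ESZ}.

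\begin{proof}[Proof of Theorem~\ref{thm:gcd}]
Since $\deg B_M<2^M$, we may assume that $M$ is large and that $M\geq4m$. Let $C_0$ be a large absolute integer constant, and put
\[ s=\lceil M/4\rceil+C_0,\qquad j=M-2s\geq1,\qquad N=\lfloor\epsilon2^{s-1}\rfloor . \]
Then $N^2>2^{j+1}$. By Lemma~\ref{lem:simple}, $B_s$ has at least $N$ simple roots $c_*$ with $a(c_*)\neq0$.

For such a root, $0$ is not periodic under $f_{c_*}$. Otherwise $a_s(c_*)=-a(c_*)$ and $a(c_*)$ would be distinct periodic points with the same image. So $0$ is not a critical value of $f_{c_*}^s$, and $f_{c_*}^s$ has $2^s$ distinct roots $x_*$. Let
\[ Q(c,x)=f_c^{2s}(x)+a , \]
with partial derivatives $Q_c$ and $Q_x$. By the chain rule, each pair $(c_*,x_*)$ satisfies
\begin{equation}\label{eq:vertical}
Q=0,\qquad Q_x=0,\qquad Q_c=B_s'(c_*)\neq0 .
\end{equation}
Also, $Q$ is monic in $x$, is congruent to $x^{4^s}$ modulo $c$, and has constant term $2c+O(c^2)$. So it is irreducible by Eisenstein's criterion.

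There is a nonzero polynomial $\Omega(c,x,y)$, of degree less than $N$ in each variable, such that $\Omega(c,a_j,a_j')=0$. Indeed, this imposes at most $2^{j+1}N$ linear conditions on $N^3$ coefficients. Let $\Omega_d(c,x)y^d$ be its leading term in $y$, and define the polynomial
\[ \widetilde\Omega(c,x)=Q_x^d\,\Omega(c,x,-Q_c/Q_x). \]
By \eqref{eq:vertical}, we have $\widetilde\Omega=(-Q_c)^d\Omega_d$ at each pair $(c_*,x_*)$. There are at least $N$ values of $c_*$, each with at least $N$ values of $x_*$, so $\Omega_d$ does not vanish at all of these pairs. Hence $Q\nmid\widetilde\Omega$, and the resultant $R(c)=\Res_x(Q,\widetilde\Omega)$ is nonzero.

Substitute $x=a_j$. Then $Q$ becomes $B_M$, and $Q_c+a_j'Q_x$ becomes $B_M'$. So $\widetilde\Omega$ becomes congruent to $Q_x^d\,\Omega(c,a_j,a_j')=0$ modulo $B_M'$. Since $R$ lies in the ideal $(Q,\widetilde\Omega)$, it follows that $\gcd(B_M,B_M')$ divides $R$.

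To bound $\deg R$, extend the valuation $-\deg$ to an algebraic closure of $\overline{\FF}_p(c)$, and let $x$ be one of the $4^s$ roots of $Q$. Decreasing induction gives $\deg f_c^i(x)\leq2^{m-2}$ for $0\leq i\leq2s$. By the chain rule, $Q_x$ and $Q_c$ have degree at most $s2^{m-1}$ at $x$, and so $\deg\widetilde\Omega(c,x)\leq Ns2^m$. Therefore
\[ \deg R\leq4^sNs2^m\leq s2^{m+3s}=O\big(M2^{m+3M/4}\big).\qedhere \]
\end{proof}

\section{Non-unit values of Misiurewicz polynomials}\label{sec:value}
In this section, $\ell$ is a proper divisor of $n$, and $q=n/\ell$.

\begin{thm}\label{thm:value}
Let $m\geq2$, and let $c_1$ be a root of $G_{m,\ell}$. Suppose either that $q\geq3$, or that $m\geq5$ and $n\leq2^{m-3}+1$. Then $G_{m,n}(c_1)$ is not an algebraic unit.
\end{thm}

We treat short periods by using parabolic parameters.

\begin{lemma}\label{lem:parabolic}
If $m\geq5$ and $n\leq2^{m-3}+1$, then $\Res(G_{m,n},G_{m,\ell})\neq\pm1$.
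\end{lemma}

\begin{proof}
On the boundary of a hyperbolic component of period $\ell$, choose $\gamma$ so that $f_\gamma$ has a point $z$ of exact period $\ell$ whose multiplier is a primitive $q$-th root of unity. Both $\gamma$ and $z$ are algebraic. Put $\xi=a_{m-1}(\gamma)+z$.

At a finite place, the points of the cycle all have absolute value $|\gamma|^{1/2}$ if $|\gamma|>1$, and are integral otherwise. Their product has absolute value $|2|^{-\ell}$. So at odd places $|\gamma|\leq1$ and $|z|=1$. At places above $2$, we have $|\gamma|=4$ and $|z|=2$, whence $|\xi|=2^e$.

We claim that $|\xi|>2^{-e}$ under every complex embedding. Let $U_k$ be the Fatou component containing $a_k(\gamma)$, and let $R_k$ be its conformal radius at that point. The $U_k$ form a cycle of $n$ bounded simply connected domains. The return map on $U_0$ is conformally conjugate to $(3w^2+1)/(w^2+3)$ on the unit disk \cite[Expos\'e IX]{DH}. So $a_k(\gamma)$ and $a_{k+n}(\gamma)$ are at pseudohyperbolic distance at most $1/3$ in $U_k$, and Koebe's distortion theorem gives $R_{k+n}\geq R_k/4$.

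The Riemann map of $U_0$ centered at $0$ is odd, so $R_1=R_0^2$. For $1\leq k<n$, we have $R_{k+1}=|2a_k(\gamma)|R_k\leq4R_k$. Thus $R_0/4\leq R_n\leq4^{n-1}R_0^2$, which gives $R_0\geq4^{-n}$ and $R_n\geq4^{-n-1}$. Writing $m-1=k+jn$ with $1\leq k\leq n$, we get $R_{m-1}\geq4^{k-j-2n-1}$. Since $-z$ lies in the Julia set, Koebe's one-quarter theorem yields
\[ |\xi|>R_{m-1}/4\geq2^{-(4n+4-2k+2j)} . \]
If $j=0$, then $4n+4-2k=4n+6-2m\leq e$. If $j\geq1$, then $4n+4-2k+2j\leq4nj+4\leq4m-4\leq e$. This proves the claim.

By the product formula, $\xi$ vanishes modulo some odd prime $\mathfrak p$. The dynatomic polynomials
\[ \Psi_k(c,Z)=\prod_{d|k}(f_c^d(Z)-Z)^{\mu(k/d)}\in\ZZ[c,Z] \]
vanish at $(\gamma,z)$ for both $k=\ell$ and $k=n$, by \cite[Theorem 4.5]{Sil}. Moreover, $\Psi_k(c,-a_{m-1})$ is $G_{m,k}$ times a monic factor of $a_{m-1}$. Since $a_{m-1}(\gamma)\equiv-z\not\equiv0\pmod{\mathfrak p}$, the parameter $\gamma$ is a common root of $G_{m,\ell}$ and $G_{m,n}$ modulo $\mathfrak p$.
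\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
Let $\lambda$ be the multiplier of the postcritical cycle of $f_{c_1}$, and let $\Phi_q$ be the $q$-th cyclotomic polynomial. Benedetto and Goksel showed that $G_{m,n}(c_1)$ is a unit times $\Phi_q(\lambda)$. (See the proof of \cite[Proposition 4.4]{BG2}, where this step does not use irreducibility.) For $\ell\leq2$, they also showed that the product of the numbers $\Phi_q(\lambda)$ over $T_\ell$ is not $\pm1$ \cite[Theorem 1.6 and the proof of Theorem 1.7]{BG2}. As $G_{m,1}$ and $G_{m,2}$ are irreducible, we may assume that $\ell\geq3$.

If $m\geq5$, then $(e-1)\ell>6\ell+4m$, so $G_{m,\ell}$ is irreducible over $\QQ$ by Theorem~\ref{thm:irred}(a). If in addition $n\leq2^{m-3}+1$, we are done by Lemma~\ref{lem:parabolic}. So we may assume that $q\geq3$, and that either $m\leq4$ or $n>2^{m-3}+1$. We will show that
\begin{equation}\label{eq:goal}
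|\Phi_q(1/\lambda)|>2^{-\ell\varphi(q)}
\end{equation}
under every complex embedding. This gives $|\Phi_q(\lambda)|>|\lambda/2^\ell|^{\varphi(q)}$. Since $\lambda/2^\ell$ is a nonzero algebraic integer, it follows that $\Phi_q(\lambda)$ is not a unit.

The cycle is repelling. At each of its points, $f_{c_1}^\ell$ permutes the external rays landing there, with a rotation number whose denominator we call $r$. The Pommerenke--Levin--Yoccoz inequality \cite{Hub} states that $\lambda=\xi\exp(w)$, where $\xi$ is a primitive $r$-th root of unity and
\begin{equation}\label{eq:PLY}
|w|^2\leq\frac{2\ell\log2}{r}\re w .
\end{equation}

Suppose that $r\geq3$. The Hubbard tree is forward invariant, so each point of the cycle has valence at least $r$ in it. Its endpoints are postcritical and not on the cycle, so there are at most $m-1$ of them. Counting endpoints gives $\ell(r-2)\leq m-3$. Hence $m\geq6$ and $q\ell>2^{\ell(r-2)}+1$. As $\ell\geq3$, we get
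\begin{equation}\label{eq:qr}
q>(8^{r-2}+1)/3\geq r .
\end{equation}
Thus $q>r$ in all cases.

Put $\kappa=2^{-\ell}$ if $r\leq4$, and $\kappa=2^{1-\ell}$ if $r\geq5$. In both cases,
\begin{equation}\label{eq:kappa}
2\kappa+\sqrt{2\kappa\ell\log2/r}<1,
\end{equation}
because the left side decreases with $\ell$ and is less than $0.98$ at $\ell=3$.

Let $\zeta$ be a primitive $q$-th root of unity, and put $d=|\zeta-1/\xi|\leq2$ and $y=|\zeta-1/\lambda|$. With $x=\re w>0$, we have $1-\exp(-x)\leq\min\{x,y\}$. By \eqref{eq:PLY},
\[ d\leq y+|1-\exp(-w)|\leq y+|w|\,\frac{1-\exp(-x)}x\leq y+\sqrt{2y\ell\log2/r}. \]
In view of \eqref{eq:kappa}, this forces $y>\kappa d^2$. Multiplying over $\zeta$ gives
\[ |\Phi_q(1/\lambda)|>\kappa^{\varphi(q)}|\Phi_q(\xi)|^2 . \]

If $r\leq4$, then $\Phi_q(\xi)$ is a nonzero rational or imaginary quadratic integer, and \eqref{eq:goal} follows. If $r\geq5$, write $\Phi_q(X)=\prod_{k|q}(X^k-1)^{\mu(q/k)}$. The factors with $r\mid k$, if there are any, multiply to $\Phi_{q/r}(X^r)$, whose value at $\xi$ is at least $1$. The exponents of the other factors have sum zero, and for these factors $4/r\leq|\xi^k-1|\leq2$. Hence
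\[ |\Phi_q(\xi)|^2\geq(2/r)^{2^{\omega(q)}}, \]
where $\omega(q)$ is the number of primes dividing $q$. Now
\[ \frac{2^{\omega(q)}\sqrt q}{\varphi(q)}\leq\prod_{p=2,3,5}\frac{2\sqrt p}{p-1}<6, \]
while $\sqrt q\geq6\log_2(r/2)$ by \eqref{eq:qr}. So $|\Phi_q(\xi)|^2\geq2^{-\varphi(q)}$, and \eqref{eq:goal} follows again.
\end{proof}

\section{Proving the fields are linearly disjoint}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q=n/\ell$ and $\delta=\gcd(n,m-1)$. By \eqref{eq:gcd}, we have $n\geq3$ and $n\nmid m-1$, so $e_n=e$. In case (a),
\begin{equation}\label{eq:casea}
qe-6n\geq5qe/8>4m .
\end{equation}
Here we use $q\geq2$ if $m\geq6$, and $q=n\geq3$ if $m=5$. In case (b), we may assume that $n_0\geq n_1$ and that (a) fails, so that $m<5+\log_2n$. In both cases, $G_{m,n}$ is irreducible over $\QQ$ by Theorem~\ref{thm:irred}.

Suppose that $G_{m,n}$ is reducible over $\QQ(c_1)$, and let $T'\subseteq T_\ell$ be the set of conjugates of $c_1$. Then $\Gal(\overline{\QQ}/\QQ)$ is transitive on $T_n$ and on $T'$, but not on their product. So $\CC^{T_n}$ and $\CC^{T'}$ have a common nontrivial irreducible constituent $V$, and
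\begin{equation}\label{eq:dimV}
\dim V<|T_\ell|\leq e2^{\ell-1}.
\end{equation}

We claim that $I$ acts trivially on $V$. As a representation of $I$, the space $\CC^{T_n}$ is the sum of the $W_C$ and of trivial representations. If the claim fails, then by Lemma~\ref{lem:wild}, a copy of $V$ in $\CC^{T_n}$ has a subspace of dimension $e-1$ supported on at most $2^{\delta-1}(2^\delta-1)$ of the $h_n$ clusters. Since $2^\delta\leq e$, Lemma~\ref{lem:uncertainty} and \eqref{eq:gcd} give
\[ \dim V\geq\frac{(e-1)h_n}{2^{\delta-1}(2^\delta-1)}\geq\frac{eh_n}{2^{2\delta-1}}\geq e2^{n-2\delta-1}\geq e2^{\ell-1}. \]
This contradicts \eqref{eq:dimV} and proves the claim.

Thus a copy of $V$ in $\CC^{T'}$ consists of functions that are constant on clusters. There are at most $h_\ell$ of these clusters, and their residues lie in $\FF_{2^\ell}$. So $\dim V\leq2^{\ell-1}$, and the $\ell$-th power of Frobenius at $2$ acts trivially on $V$. Let $L\neq\QQ$ be the Galois extension cut out by $V$. Then $2$ is unramified in $L$, with residue degrees dividing $\ell$. Moreover, $G_{m,n}$ is reducible over $L$, because $\Gal(\overline{\QQ}/L)$ fixes a nonconstant function on $T_n$. In case (a), this contradicts Theorem~\ref{thm:irred}(a) and \eqref{eq:casea}.

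In case (b), Minkowski's theorem gives a prime $p$ that ramifies in $L$, and $p$ must be odd. Choose $\sigma$ in an inertia group above $p$, and $\phi\in V\subseteq\CC^{T_n}$, such that $\sigma\phi\neq\phi$. The function $\sigma\phi-\phi$ is supported on the set $T_0$ of roots moved by $\sigma$. By Lemma~\ref{lem:uncertainty},
\[ |T_0|\geq\frac{|T_n|}{\dim V}\geq2^{M-\ell-1}. \]
Each $\gamma\in T_0$ has the same reduction as the different root $\sigma\gamma$, so it reduces to a multiple root of $B_M$ modulo $p$. A root of multiplicity $k\geq2$ contributes at least $k/2$ to $\deg\gcd(B_M,B_M')$. Theorem~\ref{thm:gcd} therefore gives $|T_0|=O(M2^{m+3M/4})$. Comparing the two bounds, and using $\ell\leq n/5$ and $m<5+\log_2n$, we find
\[ \frac n{20}\leq\frac M4-\ell\leq m+\log_2M+O(1)=O(\log n). \]
This is impossible if $n_0$ is large enough.

Hence $G_{m,n}$ is irreducible over $\QQ(c_1)$, and so
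\[ \mathrm{N}_{\QQ(c_0,c_1)/\QQ(c_1)}(c_1-c_0)=G_{m,n}(c_1). \]
If $q=2$, then we are in case (a), so $m\geq5$ and $n\leq2^{m-4}$. Theorem~\ref{thm:value} thus applies for every $q$, and shows that this norm is not a unit. Therefore $c_0-c_1$ is not a unit.
\end{proof}

\section{Appendix: A unit difference}\label{sec:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
We have
\[ G_{3,1}=c^3+2c^2+2c+2\quad\text{and}\quad G_{3,2}=c^3+c^2-c+1, \]
and these satisfy $c^3G_{3,1}(1/c-1)=G_{3,2}(c)$. So if $c_0$ is a root of $G_{3,2}$, then
\[ c_1=1/c_0-1=-c_0^2-c_0 \]
is a root of $G_{3,1}$ generating the same field. The difference $c_0-c_1=c_0(c_0+2)$ is a unit, because $G_{3,2}(0)=1$ and $G_{3,2}(-2)=-1$.
\end{proof}

The real pair is $c_0=-1.8392\ldots$ and $c_1=-1.5436\ldots$. This example is consistent with the non-unit conjecture, since $G_{3,1}(c_0)$ has norm $\pm11$.

\end{document}
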